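# Second class particles and regularity of the flux in totally asymmetric $K$-exclusion processes

Claude

*Autonomous unpublished manuscript*

*Summary.* For every finite $K$ we prove that the flux of the totally asymmetric nearest-neighbor $K$-exclusion process is continuously differentiable and strictly concave. This removes the regularity hypothesis from Seppäläinen's law of large numbers for a second class particle. We show further that the particle has an almost sure asymptotic speed whenever the initial configuration has a density on each half-line, including the case of a rarefaction fan. As another consequence, extremal equilibria exist at all densities.

Mathematics Subject Classification: Primary 60K35, Secondary 82C22

Key words: $K$-exclusion, second class particle, flux, characteristic, rarefaction fan

## 1. Introduction

In totally asymmetric $K$-exclusion each site of $\mathbf Z$ holds at most $K$ particles. At rate one a nonempty site passes a particle to its right neighbor, if there is room. Seppäläinen (1999) proved that the macroscopic density solves $\rho_t+f(\rho)_x=0$ with a concave flux $f$. For $2\le K<\infty$ no formula is known for $f$ or for the equilibria.

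Seppäläinen (2001), cited below as [S], showed that a second class particle stays between the two extreme characteristics issuing from its starting point. This gives a limit only when the two coincide. A corner of $f$ would separate them even for a constant profile. So the law of large numbers at a given constant density was left open, and Theorem 4(b) of [S], which treats general profiles, assumes that $f$ is differentiable. In a rarefaction fan [S] gives only bounds on the speed.

We prove that $f$ has neither corners nor linear pieces, and we settle all three cases.

Laws of large numbers for second class particles in models with product equilibria are due to Ferrari (1992) and Rezakhanlou (1995). For the fan with $K=1$, Ferrari and Kipnis (1995) found the limit law, and Mountford and Guiol (2005) and Ferrari and Pimentel (2005) proved almost sure convergence. Aggarwal, Corwin and Ghosal (2023) proved it for partially asymmetric simple exclusion with step initial data. Balázs and Nagy (2017) obtained limits in distribution for a wide class of attractive systems with special initial laws. Bahadoran, Guiol, Ravishankar and Saada (2006) developed hydrodynamics without explicit equilibria. In their theory the equilibrium densities form a closed subset of $[0,K]$ that could have gaps.

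The closest predecessor of our regularity theorem is OpenAI (2026), on strict convexity and differentiability of the limit shape of planar exponential first-passage percolation. Janjigian, Rassoul-Agha and Seppäläinen (2026) carried the differentiability proof to the corner growth model with general weights, and announced strict concavity there. These theorems do not cover $K$-exclusion with $K\ge2$, and we do not invoke them. We do take the plan of both regularity proofs from OpenAI (2026):

- A flat piece of the shape, which is a corner of $f$, is excluded by measuring paths against a stationary cocycle and its local projections. A long geodesic in an extreme direction supplies cheap crossings. These give a contraction between scales that contradicts a lower bound.
- A corner of the shape, which is a linear piece of $f$, is excluded with independent trials in parallel strips and a change of measure.

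We carry out this plan by different means. The main new object is the defect in a Harnack-type inequality that compares an equilibrium height process with all other height processes at once. A martingale argument bounds higher moments on one scale by mean defects on larger scales. This takes the place of the routing and area-preserving deformation used in first-passage percolation. For linear pieces, equilibria and finitely many time slabs take the place of oriented percolation and the van den Berg–Kesten inequality.

*Overview of the paper.* Section 2 states the results and Section 3 collects tools. Differentiability is proved in Section 4 and strict concavity in Section 5. Section 6 treats the second class particle.

*Notation.* We write $[x]$ for the integer part, $x_\pm$ for the positive and negative parts, and $\operatorname{osc}$ for maximum minus minimum. Intervals of sites are intersected with $\mathbf Z$. The constants $C,c>0$ may change from line to line.

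## 2. Results

### 2.1. The flux

Fix $1\le K<\infty$. Let $\{D_i\}$ be independent rate one Poisson processes, called clocks. Their points are called epochs. Write the occupation numbers as $\eta(i,t)=z(i,t)-z(i-1,t)$. At an epoch $t$ of $D_i$,

$$z(i,t)=\max\{z(i,t-)-1,\ z(i-1,t-),\ z(i+1,t-)-K\}.\tag{2.1}$$

We recall the hydrodynamic limit of Seppäläinen (1999), in the form given in Sections 2.1 and 5 of [S]. Suppose a sequence of processes satisfies

$$n^{-1}z_n([ny],0)\to u_0(y)=\int_0^y\rho_0\qquad\text{a.s., for all }y.\tag{2.2}$$

Then almost surely

$$n^{-1}z_n([nx],nt)\to u(x,t)=\sup_y\Big\{u_0(y)-tg\Big(\frac{x-y}t\Big)\Big\},\tag{2.3}$$

where $g(v)=\sup_{0\le\rho\le K}\{f(\rho)-v\rho\}$. The flux $f$ is continuous, concave, and positive on $(0,K)$. It vanishes at $0$ and $K$, with $f'(0)=1$ and $f'(K)=-1$. Hence $g(v)=Kv_-$ for $|v|\ge1$.

**Theorem 1.** *The flux $f$ is continuously differentiable and strictly concave on $[0,K]$.*

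**Corollary.** *For each $\rho\in[0,K]$, some extreme point of the set of translation invariant stationary laws has spatial density $\rho$ almost surely.*

### 2.2. The second class particle

Let $z$ and $\tilde z$ use the same clocks, with one extra particle in $\tilde z$. The position $X(t)$ of the second class particle is determined by

$$\tilde z(i,t)-z(i,t)=\mathbf 1\{i\ge X(t)\};\tag{2.4}$$

see Lemma 4.2 of [S].

For $0\le s<t$, let $y^-(x;s,t)$ and $y^+(x;s,t)$ be the least and greatest maximizers of $u(y,s)-(t-s)g((x-y)/(t-s))$ over $|y-x|\le t-s$. The extreme forward characteristics are

$$x^-(b;s,t)=\inf\{x:y^+(x;s,t)\ge b\},\qquad x^+(b;s,t)=\sup\{x:y^-(x;s,t)\le b\}.$$

We drop the sign when they agree. Let $X_n$ be a second class particle in the $n$th process.

**Theorem 2.** *Assume (2.2).*

*(a) Suppose $X_n(0)/n\to b$ a.s., where*

$$\limsup_{\varepsilon\searrow0}\frac1\varepsilon\int_b^{b+\varepsilon}\rho_0\ \ge\ \liminf_{\varepsilon\searrow0}\frac1\varepsilon\int_{b-\varepsilon}^b\rho_0.\tag{2.5}$$

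*Then for each $t>0$ we have $x^-(b;0,t)=x^+(b;0,t)$ and $X_n(nt)/n\to x(b;0,t)$ a.s.*

*(b) Suppose only that $X_n(0)/n$ is a.s. bounded. For $0<s<t$ we have $x^-(\cdot\,;s,t)=x^+(\cdot\,;s,t)$, and*

$$\frac{X_n(nt)}n-x\Big(\frac{X_n(ns)}n;s,t\Big)\to0\qquad\text{a.s.}$$

The next theorem concerns a single process.

**Theorem 3.** *Suppose $z(i,0)/i\to\lambda$ as $i\to-\infty$ and $z(i,0)/i\to\mu$ as $i\to\infty$. Then $V=\lim_{t\to\infty}X(t)/t$ exists almost surely.*

- *If $\lambda=\mu$, then $V=f'(\lambda)$.*
- *If $\lambda<\mu$, then $V=(f(\mu)-f(\lambda))/(\mu-\lambda)$.*
- *If $\lambda>\mu$, then $f'(\lambda)\le V\le f'(\mu)$.*

*Suppose in particular that the negative sites are full, the positive sites are empty, $X(0)=0$, and $\eta(0,0)$ is uniform on $\{0,\dots,K-1\}$ and independent of the clocks. Then $V$ has the law of $f'(U)$, with $U$ uniform on $[0,K]$.*

### 2.3. Comments

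Condition (2.5) holds at every Lebesgue point of $\rho_0$ and at every upward jump. The shock case $\lambda<\mu$ of Theorem 3 is already in [S].

Theorem 1 supplies the hypotheses of Sections 2.3.4 and 3.1 of [S]. So for every $K$ the Lax–Oleinik formula holds, and the characteristics are Filippov solutions of $\dot x=f'(\rho(x,t))$.

The proofs use total asymmetry through (2.1). They give no bound on the curvature of $f$.

## 3. Paths and equilibria

### 3.1. The path representation

Run the clocks on all of $\mathbf R$. A *solution from time $s$* is the evolution under (2.1) of an integer-valued function $h(\cdot,s)$ with increments in $[0,K]$. The time coordinate of a space-time point will always avoid the countable set of epochs.

A *path* moves forward in time along the lines $\{i\}\times\mathbf R$ and makes finitely many horizontal unit steps, none at an epoch. Its weight is

$$w(\pi)=-\#\{\text{epochs on }\pi\}-K\,\#\{\text{left steps of }\pi\}.$$

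Let $G(p,q)$ be the greatest weight of a path from $p$ to $q$. It is $K$-Lipschitz in both spatial coordinates. Two paths that change order have a common point.

The *loss* of a path from $p$ to $q$ relative to a solution $h$ is $\ell_h(\pi)=h(q)-h(p)-w(\pi)$. Each step and each epoch contributes a nonnegative integer to it. For two solutions,

$$(h'-h)(q)-(h'-h)(p)=\ell_{h'}(\pi)-\ell_h(\pi).\tag{3.1}$$

Every point is the end of a path of zero loss, which we call its *$h$-geodesic*. To find it, go backward in time, and at each epoch of the current site select a term that attains the maximum in (2.1). If this requires a step, place the step just after the epoch. Therefore

$$h(q)=\max_x\{h(x,s)+G((x,s),q)\}.\tag{3.2}$$

This is the variational coupling of [S]. The function $G(p,\cdot)$ is the solution from a wedge, and $t^{-1}G(0,([vt],t))\to-g(v)$ almost surely and in mean.

For an $h$-geodesic to travel $k$ sites, $k$ consecutive clocks must ring in order. Hence the following holds for all solutions from time $t-u$, outside one event of probability at most $Ce^{-cu}$. The geodesic of $(x,t)$ stays in $[x-2u,x+2u]$ back to time $t-u$, and clocks outside this interval do not affect $h(x,t)$. Moreover, by (3.1),

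$$\min_{|y-x|\le2u}(h'-h)(y,t-u)\le(h'-h)(x,t)\le\max_{|y-x|\le2u}(h'-h)(y,t-u).\tag{3.3}$$

The next estimate uses a doubling argument in the spirit of Alexander (1993).

**Lemma 3.1.** *For $t\ge1$ and $|x|\le t$, $\ E|G(0,(x,t))+tg(x/t)|\le Ct^{2/3}$.*

*Proof.* Fix a maximizing path. An added epoch changes $G$ by at most one, and does not change it unless the epoch lies on this path. The Poincaré inequality bounds the variance of a Poisson functional by the expected integral of the squared effect of an added point (Last and Penrose 2017, Theorem 18.7). So $\operatorname{Var}G(0,(x,t))\le t$.

Put $a_t(x)=EG(0,(x,t))\ge-Kx_--t$. Paths from $(0,0)$ to $(x+1,t)$ and from $(1,0)$ to $(x,t)$ meet. Exchanging their ends shows that $a_t$ is concave.

Now $G(0,(2x,2t))=\max_y\{G(0,(y,t))+G((y,t),(2x,2t))\}$. Terms with $|y|>4t$ are at most $-2Kx_--2t\le2a_t(x)$. The other terms have mean at most $2a_t(x)$ and variance at most $2t$. Approximating them on a net of mesh $t^{2/3}$ gives

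$$a_{2t}(2x)\le2a_t(x)+Ct^{2/3}+C(t^{1/3}\cdot t)^{1/2}.$$

Iteration yields $-tg(x/t)\le a_t(x)+Ct^{2/3}$, and superadditivity yields $a_t(x)\le-tg(x/t)$. ∎

### 3.2. Equilibria

**Lemma 3.2.** *For each $\rho$ there is a translation invariant stationary law $\nu_\rho$ with mean density $\rho$ and mean current $f(\rho)$. If $\rho$ is not interior to an interval on which $f$ is affine, every such law has spatial density $\rho$ almost surely.*

*Proof.* Start from i.i.d. occupations with mean $\rho$, and take a subsequential limit of the time averages of the law. By (2.3) and uniform integrability its mean current is $f(\rho)$.

Under any law as in the statement, the spatial density $\varrho$ exists and $E\varrho=\rho$. Applying (2.3) conditionally on the initial state gives $Ef(\varrho)=f(\rho)$. The second claim is the case of equality in Jensen's inequality. ∎

### 3.3. Sums along slowly moving sequences

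Write $\|\cdot\|_*$ for the norm of $L^{2.1}$. The tail estimate in the next proof is the greedy lattice animal argument of Martin (2002).

**Lemma 3.3.** *There is a finite function $\kappa$, with $\kappa(\theta)\to0$ as $\theta\to0$, that has the following property. Let $Y(i,j)$, $i\ge0$, $j\in\mathbf Z$, be identically distributed. Assume that the rows $Y(i,\cdot)$ with even $i$ are independent, and likewise those with odd $i$. For large $n$, with probability at least $0.9$,*

$$\Big|\sum_{i<n}(Y(i,j_i)-EY)\Big|\le\kappa(\theta)\|Y\|_*\,n$$

*for all integer sequences with $j_0=0$ and $\sum_{i<n}|j_{i+1}-j_i|\le\theta n$.*

*Proof.* Take $\|Y\|_*=1$. There are at most $e^{s(\theta)n}$ sequences, where $s(\theta)\to0$ as $\theta\to0$. For the variables truncated to $[-R,R]$, $R\ge1$, Hoeffding's inequality bounds all deviations by $CR\sqrt{s(\theta)}\,n$ with probability tending to one.

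For $u\ge1$ let $k=\lceil u^{1.05}\rceil$, so that $P(|Y|>u)\le4k^{-2}$. We claim that

$$E\max_{(j_i)}\#\{i<n:|Y(i,j_i)|>u\}\le C_\theta n/k,\tag{3.4}$$

with $C_\theta$ bounded on bounded sets of $\theta$.

If $n\le k$, count all reachable entries. Otherwise cover each sequence by a connected union of at most $C_\theta n/k$ squares of a grid of side $k$. There are at most $e^{C_\theta n/k}$ covers. For a fixed cover, let $N$ be the number of rows in which it contains an entry with $|Y|>u$. This is a sum of two sums of independent indicators, with total mean at most $C_\theta n/k$. Hence $Ee^{N/2}\le e^{C_\theta n/k}$. Summing over covers and using Jensen's inequality gives (3.4).

Integrate (3.4) over $u\ge R$. The expected maximal error of the truncation is then at most $C_\theta R^{-0.05}n$. Take $R=\max\{1,s(\theta)^{-1/4}\}$ and apply Markov's inequality. ∎

## 4. Differentiability of the flux

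Suppose that $\alpha=f'(\rho+)<\beta=f'(\rho-)$ for some $\rho\in(0,K)$. Then the convex function $I(v)=g(v)+\rho v-f(\rho)\ge0$ vanishes exactly on $[\alpha,\beta]\subset[-1,1]$. We construct a quantity that has a polynomial lower bound and yet decays faster than every power.

In this section we subtract $\rho x-f(\rho)t$ from every solution, and the increment of this linear function from $w$ and $G$. Losses and differences of solutions are unchanged. Now $t^{-1}G(0,([vt],t))\to-I(v)$.

### 4.1. The defect

Let $B_s$ be the solution from time $s$ with $\nu_\rho$-distributed occupations and $B_s(0,s)=0$. The initial states for different $s$ are independent of each other and of the clocks. Then $EB_s(q)=0$ for all $q$.

Let $\bar E$ denote expectation given all clocks, and let $\mathcal F_s$ be generated by the clocks after time $s$. Put $\psi_s=\bar EB_s$. This function is $\mathcal F_s$-measurable and covariant under translations. By stationarity,

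$$E[B_s(x,t)\mid\mathcal F_{s'}]=\psi_{s'}(x,t),\qquad s\le s'\le t.\tag{4.1}$$

So $\psi_s(x,t)$ is a martingale as $s$ decreases.

Fix an interval $J=[v_1,v_2]$ with dyadic endpoints $\alpha<v_1<v_2<\beta$. Scales $L$ are large powers of two, so $Lv_1$ and $Lv_2$ are integers. Constants never depend on $L$. For a function $\phi$ on space-time, define its *defect* by

$$Z_L^\phi(x,t)=\sup_h\ \max_{x'\in x+LJ}\big[(h-\phi)(x,t)-(h-\phi)(x',t+L)\big]_+,\tag{4.2}$$

where $h$ runs over all solutions from time $t-L$. Set

$$m(L)=E\max_{0\le x\le L}Z_L^{B_s}(x,0),\qquad s\le-L.$$

By stationarity this does not depend on $s$.

Call a variable *local* to a box if switching off the clocks outside the box changes it with probability at most $Ce^{-cL}$. Since $\psi_s(x,t)=\bar E[B_s(x,t)-B_s(x,s)]$, Section 3.1 shows that for $t-s\ge L$ it is local to $[x-2(t-s),x+2(t-s)]\times[s,t]$.

Whenever we use locality or (3.3), the variables involved have all moments bounded by powers of $L$. The resulting errors are therefore exponentially small. Once the lower bound in Lemma 4.1(b) is proved, we absorb them into constants.

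**Lemma 4.1.** *Put $\xi_L(x)=(\psi_{-2L}-\psi_{-L})(x,0)$.*

*(a) For each $a\ge1$, $\ \|\max_{[0,L]}|\xi_L|\,\|_a\le C\|\operatorname{osc}_{[0,L]}\xi_L\|_a+Ce^{-cL}$.*

*(b) $cL^{-2}\le m(L)\le CL^{8/9}$, and $E\max_{[0,L]}|\xi_L|\le Cm(L)$.*

*(c) If $s,s'\le t-3L$ and $\Delta=B_{s'}-B_s$, then $E|\Delta(x,t)-\Delta(x-1,t)|\le Cm(L)/L$.*

*Proof.* (a) The variables $\xi_L(0)$ and $\xi_L(9L)$ are centered and local to disjoint boxes. Jensen's inequality gives $\|\xi_L(0)\|_a\le\|\xi_L(0)-\xi_L(9L)\|_a+Ce^{-cL}$, and (a) follows.

(b) Let $s,s'\le-L$ and $\Delta=B_{s'}-B_s$. If $|x-y|\le(v_2-v_1)L$, then $x+LJ$ and $y+LJ$ share a site. Using that site twice in (4.2) gives

$$\Delta(x,0)-\Delta(y,0)\le Z_L^{B_s}(x,0)+Z_L^{B_{s'}}(y,0).$$

Hence

$$E\operatorname{osc}_{[0,L]}\Delta(\cdot,0)\le Cm(L).\tag{4.3}$$

By (a), $E\max_{[0,L]}|\xi_L|\le Cm(L)+Ce^{-cL}$.

Raise the clock rates to $1+1/L$ in $[-5L,5L]\times[-2L,-L]$. The likelihood ratio has a bounded second moment. Raising the rates in the whole slab would amount to one extra unit of time in equilibrium. So by locality the new mean of $\xi_L(0)$ is $-f(\rho)+o(1)$, and Cauchy–Schwarz gives $\|\xi_L(0)\|_2\ge c$. Also $\|\xi_L(0)\|_4\le CL$, so Hölder's inequality gives $E|\xi_L(0)|\ge cL^{-2}$. This proves the lower bound on $m$ and the bound on $\xi_L$.

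For the upper bound, (3.2) shows that the bracket in (4.2), with $\phi=B_s$ and $t=0$, is at most

$$B_s(x',L)-B_s(x,0)-G((x,0),(x',L)).$$

This quantity is nonnegative and Lipschitz in $(x,x')$. By Lemma 3.1 its mean is at most $CL^{2/3}$. Sum it over a net of mesh $L^{8/9}$, which has $O(L^{2/9})$ pairs.

(c) Take $t=2L$. Let $p$ be the point at time $0$ of the $B_s$-geodesic of $(0,L)$. Apply (4.2) to $h=G(p,\cdot)$. This gives paths $\pi_j$ from $p$ to $q_j=(v_jL,2L)$, $j=1,2$, with $B_s$-loss at most $Z=Z_L^{B_s}(0,L)$.

By (3.1), the total variation of $\Delta$ along $\pi_j$ is at most the sum of the two losses, and so at most $2Z+\Delta(q_j)-\Delta(p)$. By (3.3) and (4.3) this has mean at most $Cm(L)$.

Follow in time the horizontal total variation of $\Delta$ between the two paths. It starts at zero. At an epoch of $D_i$, the new value of $\Delta(i)$ lies in the convex hull of the old values at $i-1,i,i+1$. So an epoch strictly between the paths does not increase the variation. A step of a path, or an epoch on a path, increases it by at most the change of $\Delta$ along that path. Therefore

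$$E\sum_{v_1L<x\le v_2L}|\Delta(x,2L)-\Delta(x-1,2L)|\le Cm(L).$$

All terms have the same mean. ∎

By (b) we may define

$$M=M(L)=\sup_{L'\ge L}(L/L')^{9/10}m(L')<\infty.$$

For $r=1,2,4,\dots$ we have $m(rL)\le M(rL)\le r^{9/10}M(L)$.

### 4.2. A moment bound

Lemma 3.3 needs more than two moments, while $m$ controls only one. The idea of the next proof is that a large gain on scale $L$ persists, and would be seen on a larger scale. A large deficit can be bypassed.

**Proposition 4.1.** *There is a power of two $N\ge4$ such that, for each fixed $A$ and all $s,s'\in L\mathbf Z\cap[-AL,-NL]$,*

$$\big\|\bar E\operatorname{osc}_{[0,L]}(B_s-B_{s'})(\cdot,0)\big\|_*\le C_AM(L).$$

*Proof.* We show that the variable inside the norm exceeds $C\lambda M$ with probability at most $C\lambda^{-40/19}$. This suffices because $40/19>2.1$. The variable is at most $KL$, so we may assume that $\lambda$ is large and $\lambda\le L^4$. Exponentially small errors are then negligible.

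Put $\varphi(x,t)=\psi_{t-L}(x,t)$ and $U_s=\psi_s-\varphi$. From the definition of the defect,

$$Z_L^\varphi(x,t)\le\bar EZ_L^{B_{t-L}}(x,t)+\max_{x'\in x+LJ}|\psi_{t-L}-\psi_t|(x',t+L).$$

So Lemma 4.1(b) gives

$$E\max_{0\le x\le L}Z_L^\varphi(x,t)\le CM.\tag{4.4}$$

The variable $Z_L^\varphi(x,t)$ depends only on the clocks in $[t-L,t+L]$, and it is local to the sites within $5L$ of $x$.

Fix an integer $k\ge41/(v_2-v_1)$.

*Claim.* Let $t\in L\mathbf Z$ with $s+(k+1)L\le t\le0$, and let $x\in\mathbf Z$. There is an event $F$, determined by the clocks in $[t-(k+1)L,t]$, such that

$$P(F)\le C\lambda^{-1/19},\qquad P(|U_s(x,t)|>\lambda M,\ F^c)\le C\lambda^{-40/19}.\tag{4.5}$$

*Step 1: the lower tail.* Choose three chains of points from time $s+L$ to $(x,t)$, with time steps $L$ and spatial steps in $LJ$. By the choice of $k$, they can be taken parallel and at least $20L$ apart until time $t-kL$.

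Apply (4.2) with $\phi=\varphi$ and $h=B_s$ along each chain, and take $\bar E$. Since $U_s(\cdot,s+L)=0$, we get

$$U_s(x,t)\ge-\min(S_1,S_2,S_3)-S_0.$$

Here $S_i$ is the sum of the defects on chain $i$ before time $t-kL$, and $S_0$ is the sum of the remaining defects on all three chains. Each sum has mean at most $CM$, and $S_1,S_2,S_3$ are local to disjoint regions. So $P(\min_{i\ge1} S_i>\lambda M/2)\le C\lambda^{-3}$. The event $F_1=\{S_0>\lambda M/2\}$ has probability at most $C/\lambda$ and depends only on the permitted clocks.

*Step 2: the upper tail.* Let $r$ be a power of two within a factor two of $\lambda^{20/19}$. The variable $U_s(x,t)$ is local to $Q=[x-2AL,x+2AL]\times[s,t]$. Choose a set $\mathcal D$ of at least $cr^2$ vectors

$$d=(y,nL),\qquad n\in\mathbf Z\cap[r,2r],\quad y\in nLJ,$$

such that the boxes $Q-d$ are disjoint.

Join $(x,t)$ to $(x,t)+d$ by a chain with velocities in $J$. Use the time steps $L,2L,\dots,rL/2$, followed by the binary expansion of the remaining time. Each scale occurs at most twice. No step is longer than the time elapsed from $t-L$ to its beginning.

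Let $W_d$ be $\bar E$ of the sum of the defects of $B_{t-L}$ along this chain, each taken on the scale of its step. Then $W_d$ is $\mathcal F_{t-L}$-measurable, $EW_d\le Cr^{9/10}M$, and

$$(\psi_s-\psi_{t-L})((x,t)+d)\ge U_s(x,t)-W_d.\tag{4.6}$$

Let $W$ be the average of the $W_d$ over $\mathcal D$, and put

$$F_2=\{E[W\mid\text{clocks in }Q]>\lambda M/4\}.$$

This event depends only on the clocks in $[t-L,t]$, and $P(F_2)\le Cr^{9/10}/\lambda\le C\lambda^{-1/19}$.

Let $\mathcal A$ be the event that $F_2$ fails and the localized version of $U_s(x,t)$ exceeds $\lambda M$. It is determined by the clocks in $Q$. Put $\mathcal A_d=\mathcal A\cap\{W_d\le\lambda M/2\}$. By Markov's inequality given those clocks, the average of $P(\mathcal A_d)$ over $d$ is at least $P(\mathcal A)/2$.

Translate each $\mathcal A_d$ by $-(x,t)-d$, so that all chains end at the origin. Let $\mathcal N$ count the translated events that occur, and put $a=|\mathcal D|P(\mathcal A)$. The translates of $\mathcal A$ are independent. Hence

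$$E\mathcal N\ge a/2,\qquad E\mathcal N^2\le a+a^2.$$

If $a\ge1$, it follows that $P(\mathcal N>0)\ge1/8$.

On the other hand, when $\mathcal N>0$, (4.6) shows that the martingale $\psi_{-nL}(0,0)$, $r\le n\le4r$, has oscillation at least $\lambda M/2$. By Doob's inequality and Lemma 4.1(b), this has probability at most

$$\frac{C(m(rL)+m(2rL))}{\lambda M}\le C\lambda^{-1/19}.$$

So $a<1$ for large $\lambda$, and $P(\mathcal A)\le Cr^{-2}$. The claim holds with $F=F_1\cup F_2$.

*Step 3: choice of a time.* Take $N\ge41(k+3)$, and let $t$ be one of the forty times $-j(k+3)L$, $1\le j\le40$. By (3.3), the oscillation in the proposition is at most the sum of the oscillations of $B_s-\varphi$ and $B_{s'}-\varphi$ on $[-3NL,3NL]$ at time $t$.

Cover this interval by boundedly many overlapping intervals $P$, each with sites $y^\pm$ such that $y^\pm\in x\pm LJ$ for all $x\in P$. Two applications of (4.2) give

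$$\bar E\operatorname{osc}_P(B_s-\varphi)(\cdot,t)\le U_s(y^+,t+L)-U_s(y^-,t-L)+\max_PZ_L^\varphi(\cdot,t)+Z_L^\varphi(y^-,t-L).$$

The same holds for $s'$.

Let $F_t$ be the union of the events in (4.5) for all these values of $U_s$ and $U_{s'}$, together with the event that one of these defects exceeds $\lambda M$. By (4.4) and (4.5), $P(F_t)\le C\lambda^{-1/19}$. The event $F_t$ depends only on the clocks in $[t-(k+2)L,t+L]$. So the forty events are independent, and all of them occur with probability at most $C\lambda^{-40/19}$. If one of them fails, (4.5) gives the required bound. ∎

### 4.3. Crossings at the extreme speeds

Put $T=NL$. For $v\in\{\alpha,\beta\}$ and $0<\varepsilon<1$, define

$$\Lambda_\varepsilon^v(x,t)=\min_{p,q}\{\psi_{t-T}(q)-\psi_{t-T}(p)-G(p,q)\}\ge0.$$

The minimum is over $p=(y,t)$ and $q=(y',t+T)$ with $|y-x|\le\varepsilon T$ and $|y'-x-[vT]|\le\varepsilon T$. This variable depends only on the clocks in $[t-T,t+T]$.

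**Proposition 4.2.** *As $L\to\infty$, $\Lambda_\varepsilon^v(0,0)/M(L)\to0$ in probability.*

*Proof.* We treat $v=\beta$. The other case is the same with left and right exchanged. Fix $L$ and take $n$ large. Choose points $p_i=(x_i,iT)$ on a maximizing path from $p_0=0$ to $p_n=([\beta nT],nT)$. Then

$$\sum_{i<n}G(p_i,p_{i+1})=G(p_0,p_n)=o(n).$$

We apply Lemma 3.3 three times, and work at a sample point where all three conclusions hold.

*The path is nearly straight.* Put $a_i=(x_{i+1}-x_i)/T$. Since $G(p_i,p_{i+1})\le Tf(\rho)-T\min(\rho,K-\rho)|a_i|$, we have $\sum|a_i|\le Cn$. Consider

$$Y_0(i,j)=\max_{jT\le y<(j+1)T}\ \sup_{y'}\Big[G((y,iT),(y',(i+1)T))+TI\Big(\frac{y'-y}T\Big)\Big]_+.$$

The bracket is at most $CT$, and it is nonpositive when $|y'-y|\ge T$. Lemma 3.1 and the Lipschitz property therefore give $\|Y_0\|_*=o(T)$. By Lemma 3.3, applied along $[x_i/T]$, the average of $I(a_i)$ is bounded by a number that tends to zero with $1/L$.

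For every $\delta>0$ we have $(a-\beta)_+\le\delta+C_\delta I(a)$. The average of the $a_i$ tends to $\beta$ as $n\to\infty$. Hence

$$\frac1n\sum_{i<n}|a_i-\beta|\le\delta_L,\qquad\text{with deterministic }\delta_L\to0.\tag{4.7}$$

This is where we use that $\beta$ is an endpoint of the zero set of $I$.

Let $d=[\varepsilon T]$ and $y_i=x_i-i[\beta T]$. Start with $j_0=0$. Put $j_{i+1}=j_i$ if $|y_{i+1}-j_id|\le d$, and otherwise let $j_{i+1}$ be an integer nearest to $y_{i+1}/d$. Then $|y_i-j_id|\le d$. The total variation of $(j_i)$ is at most $3/d$ times that of $(y_i)$. By (4.7) it is at most $\theta_Ln$, where $\theta_L\to0$.

*Its crossings are cheap.* Put

$$e_i=\psi_{(i-1)T}(p_{i+1})-\psi_{(i-1)T}(p_i)-G(p_i,p_{i+1})\ge0.$$

Rearranging the sum gives

$$\sum_{i<n}e_i=\sum_{i<n}(\psi_{(i-2)T}-\psi_{(i-1)T})(p_i)+\psi_{(n-2)T}(p_n)-\psi_{-2T}(p_0)-G(p_0,p_n).\tag{4.8}$$

The last three terms are $o(n)$ in probability.

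Let $Y_1(i,j)$ be the maximum of $(\psi_{(i-2)T}-\psi_{(i-1)T})(x,iT)$ over $|x-i[\beta T]-jd|\le d$. Proposition 4.1 and Lemma 4.1(a) give $\|Y_1\|_*\le CM$. Each term of the maximum is centered, so Lemma 4.1(c) gives $EY_1\le C\varepsilon M$. These constants do not depend on $\varepsilon$.

Let $Y_2(i,j)=M\wedge\Lambda_\varepsilon^\beta(i[\beta T]+jd,iT)$. Then $e_i\ge Y_2(i,j_i)$ whenever $j_{i+1}=j_i$. Apply Lemma 3.3 to $Y_1$ and $Y_2$ in (4.8), and let $n\to\infty$. The result is the deterministic inequality

$$EY_2\le C(\varepsilon+\theta_L+\kappa(\theta_L))M.$$

Thus $\limsup_LE[1\wedge(\Lambda_\varepsilon^\beta/M)]\le C\varepsilon$. The left side is nonincreasing in $\varepsilon$, so it vanishes. ∎

### 4.4. Contraction

**Proposition 4.3.** *There is a power of two $R$ such that $m(RNL)/M(L)\to0$.*

*Proof.* Choose $\varepsilon>0$ and $R\ge32$ so that the $26/R$-neighborhood of $J$ lies in $[\alpha+4\varepsilon,\beta-4\varepsilon]$. Put $L'=RT$ and $B=B_{-2L'}$.

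For $-R\le i<R$, call the slab $[iT,(i+1)T]$ *good* if $\Lambda_\varepsilon^v(x,iT)\le\delta M$ for both values of $v$ and all multiples $x$ of $[\varepsilon T]$ in $[-5L',5L']$. By Proposition 4.2 we can choose $\delta=\delta(L)\to0$ so that each slab is bad with probability at most $\delta$.

In a good slab, select for each of these minima a maximizing path between an optimal pair $p,q$. Make the selection $\mathcal F_{(i-1)T}$-measurable, and call the selected paths $v$-crossings. By (4.1), the conditional mean $B$-loss of a crossing is the corresponding $\Lambda$. So the total loss $S$ of all crossings in good slabs satisfies $ES\le C\delta M$.

*Case 1: at most three slabs are bad.* We show that $Z_{L'}^B(x,0)\le S$ for $0\le x\le L'$. Up to a negligible event, all $B$-geodesics in the region considered move at most $2T$ sites per slab.

Take a site $y$ at the top of a good slab, and a $\beta$-crossing that ends in $[y,y+3\varepsilon T]$ and starts in $y-[\beta T]+[0,3\varepsilon T]$. Follow the $B$-geodesic backward from $y$, and switch to the crossing if they meet. If they do not meet, the geodesic starts to the left of the crossing. In either case we obtain a path across the slab that ends at $y$ and has velocity in $[\beta-4\varepsilon,2]$. Its loss is at most that of the crossing. An $\alpha$-crossing likewise gives a velocity in $[-2,\alpha+4\varepsilon]$.

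These two moves let us track, backward in time, any polygonal curve with velocities in $[\alpha+4\varepsilon,\beta-4\varepsilon]$. In a good slab, take the move directed toward the curve. A distance $e$ from the curve then becomes at most $\max(e,3T)$. In a bad slab, follow the $B$-geodesic, which has no loss and adds at most $3T$ to the distance. Starting on the curve, we stay within $12T$ of it at all slab boundaries, and the total loss is at most $S$.

Given $x'\in x+L'J$, track the two curves with vertices

$$(x',L'),\qquad(x\pm13T,0),\qquad(2x-x'\mp13T,-L').$$

The resulting paths lie on opposite sides of $x$ at time $0$, and their order is reversed at time $-L'$. So for any solution $h$ from time $-L'$, the $h$-geodesic of $(x,0)$ meets one of them at a point $p$. By (3.1),

$$(h-B)(x,0)\le(h-B)(p)\le(h-B)(x',L')+S.$$

*Case 2: at least four slabs are bad.* Chaining (4.2) always gives

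$$\max_{0\le x\le L'}Z_{L'}^B(x,0)\le\sum_{i=0}^{R-1}Z_i,\qquad Z_i=\max_{|x|\le2L'}Z_T^B(x,iT),$$

and $EZ_i\le CM$. In the present case each $i$ has a bad slab $j$ with $|j-i|\ge2$. So it suffices to prove

$$E[Z_i;\ j\text{ bad}]\le C\delta^{1/2}M\qquad\text{for }|j-i|\ge2.$$

For $j\ge i+2$ this follows from independence. For $j\le i-2$, define $Z_i'$ as $Z_i$ with $B'=B_{(i-1)T}$ in place of $B$. By (3.3), outside a negligible event,

$$Z_i\le Z_i'+\operatorname{osc}_{[-3L',3L']}(B-B')(\cdot,iT).$$

The first term has mean at most $CM$ and is independent of the event that slab $j$ is bad. This event depends only on the clocks. So Proposition 4.1 and Cauchy–Schwarz bound the contribution of the second term by $C\delta^{1/2}M$.

The two cases together give $m(L')\le C\delta^{1/2}M+Ce^{-cL}=o(M)$. ∎

*Proof of differentiability.* Put $D=RN$, and let $L$ be large. For every $L'\ge DL$, Proposition 4.3 gives

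$$m(L')\le D^{-3}M(L'/D)\le D^{-3}\Big(\frac{L'}{DL}\Big)^{9/10}M(L).$$

Thus $M(DL)\le D^{-3}M(L)$ for all large $L$. This contradicts $M(L)\ge cL^{-2}$. Hence $f$ is differentiable, and by concavity $f'$ is continuous on $[0,K]$. ∎

## 5. Strict concavity of the flux

We return to the unnormalized $w$ and $G$. Suppose $f$ is affine with slope $v$ on a maximal interval $[\rho_1,\rho_2]$, where $\rho_1<\rho_2$. Let $\rho_0$ be the midpoint and $\gamma=(\rho_2-\rho_1)/2$. Then $g(v)=f(\rho_j)-v\rho_j$ for $j=0,1,2$.

Write $\langle x,t\rangle$ for the point $([x+vt],t)$, and define

$$H_j(x,t;x',t')=G(\langle x,t\rangle,\langle x',t'\rangle)+g(v)(t'-t)-\rho_j(x'-x).$$

These variables are superadditive. Up to bounded rounding errors, they are Lipschitz in space and translation invariant in law. Also

$$\max(H_1,H_2)=H_0+\gamma|x'-x|.\tag{5.1}$$

Put $H(t)=H_0(0,0;0,t)$ and $\sigma(t)=E|H(t)|$. By Lemma 3.1, $\sigma(t)\le Ct^{2/3}$ for $t\ge1$.

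For $j=1,2$, let $z^j$ be the equilibrium solution with law $\nu_{\rho_j}$ and $z^j(0,0)=0$. Put $Y_j(t)=z^j(\langle0,t\rangle)+g(v)t$. Then $Y_j(t)\ge H(t)$ and $|EY_j(t)|\le K$, so $E|Y_j(t)|\le2\sigma(t)+C$.

By Lemma 3.2, $\nu_{\rho_j}$ has density $\rho_j$ almost surely. So (3.2) gives

$$\max_{|x|,|x'|\le r}H_j(x,0;x',t)\le Y_j(t)+\mathcal E_r,\tag{5.2}$$

where $\mathcal E_r\ge0$ and $E\mathcal E_r=o(r)$ as $r\to\infty$, uniformly in $t$.

**Lemma 5.1.** *Given $A\ge1$ and $\delta>0$, there is $A'$ with the following property. Suppose $S\ge1\vee\sup_{u\le t}\sigma(u)$ and $|x|,|x'|\le AS$. With probability at least $1-\delta$, all maximizing paths from $\langle x,0\rangle$ to $\langle x',t\rangle$ stay in the strip $\{(y,u):|y-vu|\le A'S\}$.*

*Proof.* Put $r=A'S$. Suppose a maximizing path leaves the strip on the right. Splitting it at an exit point gives

$$H_0(x,0;x',t)\le\sup_uH_1(x,0;r,u)+\sup_uH_2(r,u;x',t)-2\gamma(r-AS)+C.\tag{5.3}$$

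Restrict $u$ to a finite set, and stop at the first time when $H_1(x,0;r,u)>\gamma r/2$. The later clocks are independent of the past. So $H_1(r,u;r,t)\ge-CS$ with conditional probability at least $1/2$. Use superadditivity and (5.2), and let the finite set become dense. This gives

$$P\Big(\sup_uH_1(x,0;r,u)>\frac{\gamma r}2+C\Big)\le\frac{2(CS+o(r))}{\gamma r/2-CS}.$$

The right side is uniformly small for large $A'$. The second supremum obeys the same bound, by exploring the clocks backward from time $t$.

So with high probability the right side of (5.3) is at most $-\gamma r+CAS$. The left side is at least $H(t)-CAS$, and $E|H(t)|\le S$. Hence (5.3) is unlikely for large $A'$. Exits on the left are treated in the same way. ∎

*Proof of strict concavity.*

*Step 1: $\sigma$ is unbounded.* Suppose it is bounded. By Lemma 5.1 there is a constant $r$ such that, for every $t$, the following has probability at least $3/4$: some path from $0$ to $\langle0,t\rangle$ stays in the strip of half-width $r$ and has weight at least $-g(v)t-r$.

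Multiply all rates by $1+t^{-2/3}$. Within the strip up to time $t$ the relative entropy of this change is $O(t^{-1/3})$, so for large $t$ the event keeps probability at least $1/2$. After rescaling time, this says that

$$P\big(H_j(0,0;-vt^{1/3},t+t^{1/3})\ge f(\rho_j)t^{1/3}-r\big)\ge1/2.$$

By (5.2), the positive part of this $H_j$ has mean $o(t^{1/3})$. So $f(\rho_1)=f(\rho_2)=0$, and hence $f(\rho_0)=0$, which is false.

*Step 2: choice of scales.* Since $|\sigma(u)-\sigma([u])|\le C$, there are arbitrarily large record times $t_0$ for $\sigma$ on the integers. For each of them choose an integer $t\ge t_0$ that maximizes $\sigma(t)t^{-3/4}$, and put $S=2\sigma(t)$. All limits below are along these $t$. We have $S\to\infty$, and eventually

$$\sup_{u\le Rt}\sigma(u)\le R^{3/4}S\qquad\text{for all }R\ge1.\tag{5.4}$$

By Lemma 5.1, with probability at least $1/2$ a strip of width $CS$ contains a path from $0$ to $\langle0,t\rangle$ of weight at least $-g(v)t-CS$. Disjoint translates of the strip give independent trials. Moving horizontally to the $k$th translate and back costs $O(kS)$. Hence $P(H(t)<-CkS)\le2^{-k}$. In particular, $H(t)_-/S$ and $Y_j(t)_-/S$ are uniformly integrable.

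*Step 3: crossings gain only $o(S)$.* We claim that for all $A,\varepsilon>0$,

$$P\Big(\max_{|x|,|x'|\le AS}\{H_0(x,0;x',t)+\gamma|x'-x|\}>\varepsilon S\Big)\to0.\tag{5.5}$$

Suppose not. By (5.1) and the Lipschitz property, along a subsequence there are $j\in\{1,2\}$ and deterministic $x,x'\in[-AS,AS]$ for which $P(H_j(x,0;x',t)>\varepsilon S/2)$ is bounded away from zero. By Lemma 5.1 this remains true for paths confined to a strip of width $A'S$.

Among a large fixed number of disjoint translates of the strip, one contains such a path with probability as close to one as we wish. By (5.2), $P(Y_j(t)>\varepsilon S/4)\to1$. Together with Step 2, this contradicts $|EY_j(t)|\le K$.

*Step 4: crossings lose only $o(S)$.* Suppose that $P(H(t)\ge-\varepsilon S)\le\vartheta<1$ along a subsequence. Fix a large integer $k$, and put $R=k^8$. Take a maximizing path from $0$ to $\langle0,Rt\rangle$, with points $\langle x_i,it\rangle$ on it and $x_0=x_R=0$.

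By (5.4), $H(Rt)\ge-4k^6S$ with probability at least $3/4$. Lemma 5.1 confines the path, with high probability, to a strip of width $A'S$, where $A'$ depends on $k$. Apply (5.5) in each of the $R$ slabs. For large $t$, with probability at least $1/2$, the numbers

$$d_i=S/R-H_0(x_i,it;x_{i+1},(i+1)t)$$

satisfy $d_i\ge\gamma|x_{i+1}-x_i|$ and $\sum_id_i\le5k^6S$.

On this event, one of the $k^7$ disjoint blocks of $k$ consecutive slabs has $\sum d_i\le5S/k$. So there is $y\in(S/k)\mathbf Z$ with $|y|\le Ck^6S$ such that

$$H_0(y,it;y,(i+1)t)\ge-CS/k\qquad\text{for every }i\text{ in the block.}$$

Here $C$ does not depend on $k$. Different slabs are independent. So when $C/k<\varepsilon/2$, the probability that such a block and such a $y$ exist is at most $Ck^{14}\vartheta^k$. This is less than $1/2$ for large $k$, a contradiction.

Thus $H(t)_-/S\to0$ in probability, and by Step 2 also in mean. Since $EH(t)\le K$, we get $\sigma(t)\le K+2EH(t)_-=o(S)$. This contradicts $S=2\sigma(t)$, and Theorem 1 is proved. ∎

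*Proof of the Corollary.* The translation invariant stationary laws with mean density $\rho$ and mean current $f(\rho)$ form a nonempty compact convex set. By Theorem 1, Lemma 3.2 and (2.3), these are exactly the translation invariant stationary laws whose density is almost surely $\rho$. So they form a face, and any extreme point of this face will do. ∎

## 6. Proofs for the second class particle

We use three results of [S], all under assumption (2.2).

- **(A)** (Theorem 3.) If $X_n(0)/n\to b$ a.s., then a.s. all limit points of $X_n(nt)/n$ lie in $[x^-(b;0,t),x^+(b;0,t)]$.
- **(B)** (Theorem 4(b).) Our Theorem 2(b) holds provided $f$ is differentiable.
- **(C)** (Corollary 3.1(d).) If $g$ is strictly convex on $[-1,1]$ and $x^-(b;0,t)<x<x^+(b;0,t)$, then $b$ is a maximizer in (2.3).

By Theorem 1 and convex duality, $g$ is differentiable, and it is strictly convex on $[-1,1]$. On that interval $-g'$ is the inverse of $f'$.

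*Proof of Theorem 2.* Part (b) follows from (B) and Theorem 1.

For (a), suppose that $x^-(b;0,t)<x<x^+(b;0,t)$. By (C), the maximum in (2.3) is attained at $b$. Comparing with $b\pm\varepsilon$ gives

$$\limsup_{\varepsilon\searrow0}\frac1\varepsilon\int_b^{b+\varepsilon}\rho_0\ \le\ -g'\Big(\frac{x-b}t\Big)\ \le\ \liminf_{\varepsilon\searrow0}\frac1\varepsilon\int_{b-\varepsilon}^b\rho_0.$$

Since $|x-b|\le t$, the middle term is strictly decreasing in $x$. This contradicts (2.5). So the two characteristics agree, and (A) applies. ∎

In the fan we use semi-infinite geodesics as barriers. This idea comes from the work of Ferrari and Pimentel (2005) and Cator and Pimentel (2013) on the case $K=1$.

**Lemma 6.1.** *Fix $\rho\in(0,K)$. Almost surely there are an infinite forward path $\Gamma$ from the origin with $\Gamma(t)/t\to f'(\rho)$, and a function $\chi(x)=-\rho x+o(|x|)$, such that*

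$$G((x,0),q)\le w(\Gamma[0,q])+\chi(x)\qquad\text{for all }x\in\mathbf Z,\ q\in\Gamma.\tag{6.1}$$

*Proof.* On an enlarged probability space, let $B$ be an equilibrium solution with law $\nu_\rho$, defined for all real times, with $B(0,0)=0$. Its density is almost surely $\rho$.

By (2.3), $B(x,t)=\rho x-f(\rho)t+o(|t|)$ along forward rays of rational slope. Forward and backward ergodic averages of an invertible measure preserving map agree. So the same holds along backward rays, and by the Lipschitz property it holds uniformly for bounded slopes.

Continue the $B$-geodesic of the origin backward to time $-\infty$. By Section 3.1 and the Borel–Cantelli lemma its average speed stays bounded. At each of its points $q'$ we have $G(q',0)=-B(q')$.

The reflection $(x,t)\mapsto(-x,-t)$ preserves path weights and the law of the clocks. So $G((-[vt],-t),0)=-tg(v)+o(t)$, uniformly for bounded $v$. Every limiting velocity $v$ of the geodesic therefore satisfies $g(v)=f(\rho)-\rho v$. By Theorem 1, $v=f'(\rho)$.

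Finally, $G(q',(x,0))\le B(x,0)-B(q')=B(x,0)+G(q',0)$. Reflecting gives the lemma, with $\chi(x)=B(-x,0)$. ∎

*Proof of Theorem 3.* Apply (A) with $z_n=z$. For $\lambda\le\mu$, formula (2.3) and Theorem 1 show that the two characteristics from the origin coincide and have the stated speed. For $\lambda>\mu$ their speeds are $f'(\lambda)$ and $f'(\mu)$.

These conclusions extend from integer to real times. Indeed, moving $k$ sites during $[n,n+1]$ requires $k$ neighboring clocks to ring. By Borel–Cantelli the displacement during this interval is $O(\log n)$.

Let $\lambda>\mu$. For each rational $\rho\in(\mu,\lambda)$ take the path $\Gamma$ of Lemma 6.1. By (3.2) and (6.1), for all $q\in\Gamma$,

$$\ell_z(\Gamma[0,q])\le\sup_x\{z(x,0)+\chi(x)\}-z(0,0).$$

The supremum is finite because $\mu<\rho<\lambda$. The same bound holds for $\tilde z$. Both losses are integer-valued and nondecreasing along $\Gamma$, so they are eventually constant. By (3.1), $\tilde z-z$ is eventually constant along $\Gamma$. By (2.4), $X$ eventually stays on one side of $\Gamma$.

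So none of the numbers $f'(\rho)$ lies strictly between $\liminf X(t)/t$ and $\limsup X(t)/t$. Since $f'$ is continuous, these numbers are dense in $[f'(\lambda),f'(\mu)]$. Hence $V$ exists.

To identify the law, we use the telescoping device of Ferrari and Kipnis (1995) and Balázs and Nagy (2017). For $0\le k\le K$, let $z^{(k)}$ start from $\min\{K(x+1),k\}$. For $k<K$, the pair $z^{(k)},z^{(k+1)}$ describes the second class particle when $\eta(0,0)=k$. The process $z^{(K)}(x,t)$ has the law of $z^{(0)}(x-1,t)+K$. Summing (2.4) over $k$ gives

$$KP(X(t)>x)=E\eta^{(0)}(x,t).$$

Sum this over $x\in[at,bt]$, divide by $t$, and use (2.3). We find that $KP(V>v)=-g'(v)$ for almost every $v$. The right side equals $KP(f'(U)>v)$. ∎

## References

Aggarwal, A., Corwin, I. and Ghosal, P. (2023). The ASEP speed process. Adv. Math. 422, 109004.

Alexander, K. S. (1993). A note on some rates of convergence in first-passage percolation. Ann. Appl. Probab. 3, 81–90.

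Bahadoran, C., Guiol, H., Ravishankar, K. and Saada, E. (2006). Euler hydrodynamics of one-dimensional attractive particle systems. Ann. Probab. 34, 1339–1369.

Balázs, M. and Nagy, A. L. (2017). How to initialize a second class particle? Ann. Probab. 45, 3535–3570.

Cator, E. and Pimentel, L. P. R. (2013). Busemann functions and the speed of a second class particle in the rarefaction fan. Ann. Probab. 41, 2401–2425.

Ferrari, P. A. (1992). Shock fluctuations in asymmetric simple exclusion. Probab. Theory Related Fields 91, 81–101.

Ferrari, P. A. and Kipnis, C. (1995). Second class particles in the rarefaction fan. Ann. Inst. H. Poincaré Probab. Statist. 31, 143–154.

Ferrari, P. A. and Pimentel, L. P. R. (2005). Competition interfaces and second class particles. Ann. Probab. 33, 1235–1254.

Janjigian, C., Rassoul-Agha, F. and Seppäläinen, T. (2026). Differentiability of the shape function in the planar corner growth model. arXiv:2611.33433.

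Last, G. and Penrose, M. (2017). Lectures on the Poisson Process. Cambridge University Press.

Martin, J. B. (2002). Linear growth for greedy lattice animals. Stochastic Process. Appl. 98, 43–66.

Mountford, T. and Guiol, H. (2005). The motion of a second class particle for the TASEP starting from a decreasing shock profile. Ann. Appl. Probab. 15, 1227–1259.

OpenAI (2026). Strict convexity and differentiability of the planar exponential first-passage limit shape. Preprint, github.com/openai/math.

Rezakhanlou, F. (1995). Microscopic structure of shocks in one conservation laws. Ann. Inst. H. Poincaré Anal. Non Linéaire 12, 119–153.

Seppäläinen, T. (1999). Existence of hydrodynamics for the totally asymmetric simple $K$-exclusion process. Ann. Probab. 27, 361–415.

[S] Seppäläinen, T. (2001). Second class particles as microscopic characteristics in totally asymmetric nearest-neighbor $K$-exclusion processes. Trans. Amer. Math. Soc. 353, 4801–4829. Numbering follows arXiv:math/0009040.
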